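# Smooth two-fluid interfaces do not splash, in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fefferman–Ionescu–Lie and Coutand–Shkoller proved that the interface between two planar irrotational ideal fluids cannot self-intersect while the interface and one of the two velocities stay smooth. We prove this in every dimension. We also allow vorticity in both fluids, under an integrability condition that is automatic in bounded planar containers. For irrotational flow in a bounded container we remove the hypothesis on the velocity altogether: an interface that remains a $C^4$ immersion remains embedded and does not reach the wall. One lemma uses coordinates adapted to the flow between nearly touching interfaces that Y. Kim introduced for composite materials.

## 1. Introduction

Let $n\ge2$. The container $\mathcal D$ is a connected open subset of $\mathbb R^n$ or $\mathbb T^{n-1}\times\mathbb R$ with smooth, compact, possibly empty boundary. A closed embedded hypersurface $\Gamma_t\subset\mathcal D$, not necessarily connected, separates two fluids occupying $\Omega_t^+$ and $\Omega_t^-$. Put $S_t=\Gamma_t\cup\partial\mathcal D$. The two-fluid Euler equations are

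$$
\begin{aligned}
&\rho^\pm(\partial_t+u^\pm\cdot\nabla)u^\pm=-\nabla p^\pm,\qquad \operatorname{div}u^\pm=0&&\text{in }\Omega_t^\pm,\\
&u^\pm\cdot\nu=V&&\text{on }\partial\Omega_t^\pm,\\
&p^+-p^-=\sigma H+(\rho^+-\rho^-)gx_n&&\text{on }\Gamma_t .
\end{aligned}\tag{1}
$$

Here $\rho^\pm>0$, $\sigma\ge0$ and $g$ are constants, and gravity has been absorbed into the pressures. The unit normal is $\nu$, and $V$ is the normal speed, which vanishes on the wall. We set $H=\operatorname{div}_\Gamma\nu$, with $\nu$ pointing into $\Omega^-_t$. A *solution on $[0,T)$* is smooth up to the boundary of each fluid for $t<T$.

A *splash* is a self-contact of an interface that remains locally smooth. We include contact along larger sets, often called a splat.

### Previous results

If one fluid is replaced by vacuum, splashes occur. This was proved by Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [3] in the plane, and by Coutand and Shkoller [6] in three dimensions and with vorticity.

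For two fluids the known results are planar.

* Fefferman, Ionescu and Lie [9] exclude splashes for irrotational flow in $\mathbb T\times\mathbb R$. They assume space-time bounds on the interface in $C^4$ and on the trace of one velocity in $C^3$.
* Coutand and Shkoller [7] exclude them for irrotational flow when $H$ and the trace of one velocity are bounded in $W^{2,\infty}(\Gamma_t)$ and the interface stays away from the wall.
* Coutand [5] and Geng and Granero-Belinchón [10] give conditions that exclude contact with the bottom.
* Bulut [2] and Hao [11] treat an irrotational ideal fluid next to a viscous or a viscous conducting fluid, under a priori bounds on the flow.

Córdoba, Enciso and Grubic [4] construct stationary two-fluid splashes of lower regularity. To our knowledge, the no-splash problem for (1) has remained open in three dimensions, and for ideal fluids with vorticity in every dimension.

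### New results

**Theorem A.** *Let $n\ge2$, let $\mathcal D$ be bounded, and consider an irrotational solution on $[0,T)$. Suppose $\Gamma_t=z(\Sigma,t)$, where $\Sigma$ is a closed manifold and $z\in C^4(\Sigma\times[0,T])$. Suppose $z(\cdot,t)$ is an embedding for $t<T$ and an immersion for $t=T$. Then $z(\cdot,T)$ is an embedding, and its image does not meet $\partial\mathcal D$.*

No bound on either velocity is assumed, and any number of sheets may approach the same point. This statement is new even for $n=2$.

For the second theorem, put $\omega_{ij}=\partial_iu_j-\partial_ju_i$ and $\omega(e,f)=\omega_{ij}e_if_j$. On $\Gamma_t$ define

$$
b^\pm=\max_{e,f\text{ unit tangent}}|\omega^\pm(e,f)|,\qquad
N^\pm=|u^\pm|+|\nabla_\Gamma u^\pm|+|\nabla_\Gamma^2u^\pm| .
$$

Thus $b^\pm=0$ if $n=2$, and $b^\pm=|\nu\cdot\operatorname{curl}u^\pm|$ if $n=3$.

For $x\in\Gamma_t$, let $\ell^\pm(x,t)$ be the length of the longest open normal segment that starts at $x$ and lies in $\Omega_t^\pm$. Let $d(t)$ be the infimum of $\min(1,\ell^+,\ell^-)$ over $\Gamma_t$. When the curvature is bounded, a positive lower bound on $d$ excludes both self-contact and contact with the wall, by Lemma 1(b).

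**Theorem B.** *Let $n\ge2$ and consider a solution on $[0,T)$, $T<\infty$, in any container. Suppose that for some $M$:*

* **(B1)** $|\nabla_\Gamma\nu|+|\nabla_\Gamma^2\nu|+\sigma|\nabla_\Gamma^2H|\le M$ *on $\Gamma_t$, and* $\|u^\pm\|_{L^2(\Omega_t^\pm)}\le M$;
* **(B2)** $\min(N^+,N^-)\le M$ *at each point of $\Gamma_t$;*
* **(B3)** $\displaystyle\int_0^T\big(\|\omega^\pm\|_{L^{n+1}(\Omega_t^\pm)}+\|b^\pm\|_{L^\infty(\Gamma_t)}\big)\,dt<\infty$.

*Then $\inf_{t<T}d(t)>0$. If moreover $b^\pm=0$ and $\|\omega^\pm\|_{L^{n+1}}\le M$, then $d(t)\ge\exp(-Ce^{Ct})$. Here $C$ depends on $M$, the container, the physical constants and the initial data, but not on $T$.*

In a bounded container the $L^2$ bound follows from conservation of energy. For $n=2$, the rest of (B1) and (B2) follow from the hypotheses of [7].

Condition (B3) is vacuous for irrotational flow. It is automatic in a bounded planar container, where vorticity is transported. In a bounded three-dimensional container it follows from the Beale–Kato–Majda condition $\omega^\pm\in L^1_tL^\infty_x$. If the vortex lines are initially tangent to the interface, it reduces to $\omega^\pm\in L^1_tL^4_x$.

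Neither theorem asserts that the interface stays smooth.

### Method

To prove piecewise smoothness in composites, Kim [12] differentiates along a flow that preserves two nearly touching graphs at once. The flow is obtained by interpolating linearly between the graphs. He works with components adapted to this flow, and removes jumps by subtracting Heaviside terms. The same vector fields appear in Kim–Shin [13] and, independently, in Dong–Xu [8].

In Lemma 2 we use these fields, which preserve the standard normalized height, in the film of fluid trapped between two sheets. We show that the flux through the film is determined, up to controlled errors, by the velocity on one face. Hence the film can collapse only if that face is stretched without bound (Section 3). The pressure jump condition gives an upper bound on the stretching (Section 4). For Theorem A we also prove pressure estimates that are uniform in the distances between sheets (Section 6).

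The density-weighted velocity difference in Section 4 comes from [9], and a planar Riccati equation for the sheet strength appears in [7]. We use the Riccati structure in the one-sided manner of Oleinik's estimate.

We write $x=(x',x_n)$, and $B_r'$ for a ball in $\mathbb R^{n-1}$. Unless stated otherwise, $c$ and $C$ depend only on $n$, $M$, $\mathcal D$ and the physical constants. In the periodic case local arguments are made in the covering space.

## 2. Nearby sheets

Let $\Omega$ be one of the two fluids and $\ell$ the corresponding thickness. The square-root bound in the next lemma is familiar from Li–Vogelius [14].

**Lemma 1.** *Suppose the principal curvatures of $S_t$ are bounded by $M$. There is $\ell_0\in(0,1)$ with the following properties. Choose coordinates so that $0\in\Gamma_t$ and $e_n$ is the normal at $0$ pointing into $\Omega$. Let $x_n=\varphi(x')$ be the sheet through $0$, and put $\ell=\ell(0,t)$.*

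*(a) If $\ell\le\ell_0$, then $S_t$ contains a graph $\psi>\varphi$ over $B'_{\sqrt\ell}$ with*

$$
\psi(0)=\ell,\qquad|\nabla\varphi|+|\nabla\psi|\le C\sqrt\ell,\qquad|\nabla^2\varphi|+|\nabla^2\psi|\le C .
$$

*The region between the two graphs lies in $\Omega$.*

*(b) If $a\le\min(\ell_0,\ell^+(0,t),\ell^-(0,t))$, then $S_t\cap B_{a/3}$ is contained in the graph of $\varphi$.*

*Proof.* We use a standard consequence of bounded curvature. There is $r_0\in(0,1)$ such that every $y\in S_t$ whose tangent plane has slope at most $1$ lies on a graph $f$ over $B'_{4r_0}(y')$. This graph is contained in $S_t$, and $|\nabla f|\le2$, $|\nabla^2f|\le C$. Such graphs are open in $S_t$. So two of them over the same ball either coincide or are disjoint.

Let $y\in S_t$ be close to $0$ but not on the graph of $\varphi$. Let $\gamma$ be a unit speed geodesic of $S_t$ through $y$, and let $\vartheta(\tau)$ be the value of $x_n-\varphi(x')$ at $\gamma(\tau)$. The zero set of $\vartheta$ in $[-r_0,r_0]$ is open and closed, so it is empty. Also $|\vartheta(0)|\le3|y|$ and $|\vartheta''|\le C$. Taylor's formula at $\tau=\pm|y|^{1/2}$ gives $|\vartheta'(0)|\le C|y|^{1/2}$.

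Thus the tangent plane at $y$ has slope at most $C|y|^{1/2}$. So $y$ lies on a graph $f$ over $B'_{r_0}$ with $0<|f(0)|\le3|y|$. This proves (b).

Taking $y=\ell e_n$ gives $\psi$ and its bounds. A point of $S_t$ between $\varphi$ and $\psi$ over $B'_{\sqrt\ell}$ would lie on a third graph, strictly between them. That graph would cut the normal segment at $0$, which is impossible. ∎

By (a), a normal segment of length at most $\ell_0$ ends transversally on $S_t$. Hence $\min(\ell,\ell_0)$ is continuous in $(x,t)$ for $t<T$.

## 3. A film collapses only if it is stretched

Let $R\le1$. Let $\varphi,\psi$ be functions on $B'_{2R}$ with

$$
0<h:=\psi-\varphi\le KR^2,\qquad|\nabla\varphi|+|\nabla\psi|\le KR,\qquad|\nabla^2\varphi|+|\nabla^2\psi|\le K.\tag{2}
$$

Put $L_r=\{|x'|<r,\ \varphi<x_n<\psi\}$, so that $|L_{2R}|\le CR^{n+1}$. Let $u=(u',u_n)$ be smooth and divergence free on $\overline{L_{2R}}$. In Lemmas 2 and 3 the constants depend only on $n$ and $K$.

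Set $s=(x_n-\varphi)/h$. Kim's flow translates $x'$ and keeps $s$ fixed. Its generators, and the components of $u$ along them, are

$$
Y_i=\partial_i+\pi_i\partial_n,\qquad v_i=u_i+\pi_iu_n,\qquad\text{where }\pi=(1-s)\nabla\varphi+s\nabla\psi,\quad i<n.
$$

In the coordinates $(x',s)$, the field $Y_i$ is the $i$th partial derivative, $\partial_s=h\partial_n$, and $dx=h\,ds\,dx'$. Define

$$
v^0=v|_{s=0},\qquad Q=\int_\varphi^\psi u'\,dx_n .
$$

**Lemma 2.** *Let $\zeta\in C_c^\infty(B_R')$ satisfy $R|\nabla\zeta|+R^2|\nabla^2\zeta|\le K$. Then*

$$
\Big|\int(Q-hv^0)\cdot\nabla\zeta\,dx'\Big|\le C\int_{L_R}\big(|u|+R|\omega|\big)\,dx .
$$

*Proof.* Since $\partial_s\pi=\nabla h$, we have

$$
\partial_sv_i=h\partial_nu_i+(\partial_ih)u_n+h\pi_i\partial_nu_n=Y_i(hu_n)+h\omega_{ni}.
$$

Use $u'=v-\pi u_n$ and $\int_0^1v\,ds=v^0+\int_0^1(1-s)\partial_sv\,ds$. This gives

$$
Q_i-hv_i^0=h\int_0^1\Big[(1-s)\big(Y_i(hu_n)+h\omega_{ni}\big)-\pi_iu_n\Big]ds .
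$$

Multiply by $\partial_i\zeta$ and integrate by parts along the flow. No boundary terms arise, because the flow preserves both faces. The integral in the lemma therefore equals

$$
\int_{L_R}\Big[(1-s)h\,\omega_{ni}\partial_i\zeta-u_n\big((1-s)\operatorname{div}(h\nabla\zeta)+\pi\cdot\nabla\zeta\big)\Big]dx .
$$

By (2), the coefficient of $\omega$ is $O(R)$ and that of $u_n$ is $O(1)$. ∎

**Lemma 3.** *Suppose $|u|\le U$ on the lower face and $|u\cdot\nu|\le U$ on the upper face. Then*

$$
\int_{L_R}\big(|u|+R|\omega|\big)\le CR^{n+1}\big(U+\|u\|_{L^2(L_{2R})}+\|\omega\|_{L^{n+1}(L_{2R})}\big).
$$

*Proof.* Put

$$
I(r)=\int_{L_r}|u|^2,\qquad J(r)=\int_{B_r'}|u(x',\psi(x'))|^2dx',\qquad W=\int_{L_{2R}}|\omega|^2 .
$$

Let $\tau=R/(2n+2)$ and $R\le r\le2R-\tau$. Let $\eta(x')$ be a standard cutoff, equal to $1$ on $B_r'$ and supported in $B'_{r+\tau}$.

First integrate the Rellich identity

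$$
\operatorname{div}\big(\tfrac12|u|^2e_n-u_nu\big)=u_j\omega_{nj}
$$

against $\eta$. The flux through the upper face, per unit $dx'$, is $\frac12|u|^2-u_n\,u\cdot(-\nabla\psi,1)$. This is at least $\frac14|u|^2-CU^2$. Hence

$$
J(r)\le C\big(R^{n-1}U^2+R^{-1}I(r+\tau)+RW\big).\tag{3}
$$

Next let $G=\eta\,(x_n-\varphi)(\psi-x_n)\ge0$. It vanishes on both faces. By (2), $G\le CR^4$, $|\nabla G|\le CR^2$ and $\Delta G\le-2\eta+CR^2$. Since $\Delta u_j=\partial_i\omega_{ij}$,

$$
\Delta\tfrac12|u|^2\ge\partial_i(u_j\omega_{ij})-\tfrac12|\omega|^2 .
$$

Multiply by $G$ and apply Green's formula. Using $R^2|u||\omega|\le R|u|^2+R^3|\omega|^2$, we get

$$
I(r)\le C\big(R^{n+1}U^2+R^2J(r+\tau)+R\,I(r+\tau)+R^3W\big).
$$

With (3) this gives, for $r\le 2R-2\tau$,

$$
I(r)\le C\big(R^{n+1}U^2+R^3W+R\,I(r+2\tau)\big).
$$

Iterating $n+1$ times yields

$$
I(R)\le C\big(R^{n+1}U^2+R^3W+R^{n+1}I(2R)\big).
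$$

Finally, Hölder's inequality gives

$$
W\le CR^{n-1}\|\omega\|_{L^{n+1}}^2,\qquad\int_{L_R}|\omega|\le CR^n\|\omega\|_{L^{n+1}},\qquad\int_{L_R}|u|\le CR^{\frac{n+1}2}I(R)^{\frac12}.
$$

These estimates prove the lemma. ∎

Now return to (1). Let $u$ be the velocity of one fluid and $\ell$ its thickness. Define the *stretching rate* on $\Gamma_t$ by

$$
\Lambda=\max_{e\text{ unit tangent}}e\cdot\partial_eu .
$$

Write $D_t=\partial_t+u\cdot\nabla$. A tangent vector transported by the flow satisfies $D_te=\partial_eu$. Differentiating $\nu\cdot e=0$ gives

$$
D_t\nu=-\nu_j\nabla_\Gamma u_j=-\nabla_\Gamma V+u_j\nabla_\Gamma\nu_j.\tag{4}
$$

**Proposition 4.** *Let $X(t)\in\Gamma_t$, $t_0\le t\le t_*<T$, be a trajectory of $u$. Let $0<\ell_*\le\min(\ell_0,\ell(X(t_0),t_0))$. Suppose that on this time interval:*

* *the curvatures of $S_t$, $|V|$, $|\nabla_\Gamma V|$ and $\|u\|_{L^2}$ are at most $M$;*
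* *$|u|\le U$ on $\Gamma_t$, where $U\ge1$;*
* *$\Lambda\le\bar\Lambda(t)$ within intrinsic distance $\sqrt{\ell_*}$ of $X(t)$, where $\bar\Lambda\ge0$.*

*Then*

$$
\ell(X(t_*),t_*)\ge\frac{\ell_*}2\exp\Big(-C\int_{t_0}^{t_*}\mathcal A\,dt\Big),\qquad\mathcal A=U+\bar\Lambda+\|\omega\|_{L^{n+1}} .
$$

*Proof.* Write $\ell(t)=\ell(X(t),t)$. Suppose $2\delta\le\ell_*$, and let $[t_1,t_2]$ be an interval on which $\delta\le\ell\le2\delta$, with $\ell(t_1)=2\delta$ and $\ell(t_2)=\delta$. We claim that

$$
\int_{t_1}^{t_2}\mathcal A\,dt\ge c.\tag{5}
$$

This suffices. Indeed, if $\ell(t_*)\le2^{-j}\ell_*$, continuity gives $j$ such intervals with disjoint interiors, so $j\le C\int\mathcal A$.

*A moving frame.* Let $\nu(t)$ be the normal at $X(t)$ pointing into the fluid. By (4), $|\dot\nu|\le CU$. Choose rotations $O(t)$ with $Oe_n=\nu$ and $\dot O=(\dot\nu\otimes\nu-\nu\otimes\dot\nu)O$. In the frame with origin $X(t)$ and axes $O(t)$, the velocity is

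$$
O^T\big(u(X+Ox,t)-\dot X\big)-O^T\dot Ox .
$$

We call it $u$ again. It is divergence free and vanishes at the origin. The added rigid motion does not change $\Lambda$. On the unit ball it changes the velocity and the vorticity by at most $CU$.

Put $R=\varepsilon\sqrt\delta$, with $\varepsilon$ a small fixed constant. Lemma 1 gives graphs $\varphi,\psi$ satisfying (2), with

$$
|h(x',t)-\ell(t)|\le C\varepsilon\delta\le\delta/4\qquad\text{on }B'_{2R}.\tag{6}
$$

They are smooth in $t$ by the implicit function theorem. Both faces move with the fluid, so $\partial_th+\operatorname{div}Q=0$.

*The lower face.* Fix $|x'|\le R$. Let $\gamma(\tau)=(\tau x',\varphi(\tau x'))$ and $f(\tau)=u(\gamma(\tau))\cdot\dot\gamma(\tau)$. Then $f(0)=0$ and $f(1)=v^0(x')\cdot x'$. Moreover $\dot f\le\bar\Lambda|\dot\gamma|^2+CU|\ddot\gamma|$. Thus

$$
v^0(x')\cdot x'\le C(\bar\Lambda+U)|x'|^2.\tag{7}
$$

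*The mass balance.* Take $\zeta=\chi(|x'|/R)$. Here $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Since $\chi'\le0$, (7) gives $v^0\cdot\nabla\zeta\ge-C(\bar\Lambda+U)$. By Lemmas 2 and 3,

$$
\frac d{dt}\int h\zeta\,dx'=\int Q\cdot\nabla\zeta\,dx'\ge-CR^{n+1}\mathcal A .
$$

By (6), $\int h\zeta$ decreases between $t_1$ and $t_2$ by at least $\frac\delta2\int\zeta\ge cR^{n+1}$. This proves (5). ∎

## 4. An upper bound on stretching

Let $u,p,\rho,b,N$ refer to one fluid, and let a tilde denote the other.

**Lemma 5.** *Assume the geometric bounds in (B1). Let $X(t)\in\Gamma_t$, $t_1\le t\le t_2$, be a trajectory of $u$ along which $\tilde N\le M$. There are $C,c_0>0$ such that the following hold along $X$.*

*(a) $|u(t)|\le C(1+|u(t_1)|)e^{C(t-t_1)}$.*

*(b) Suppose $|u|\le U$ with $U\ge1$. Suppose also that either $b\equiv0$ or $\int_{t_1}^{t_2}(b+U)\,dt\le c_0$. Then*

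$$
\Lambda(t)\le\max(\Lambda(t_1),0)+b(t)+CU .
$$

*Proof.* Let $P=I-\nu\otimes\nu$ and $\kappa=\tilde\rho/\rho$. On the interface put

$$
\xi=u-\kappa\tilde u,\qquad w=P\xi,\qquad q=(p-\tilde p)/\rho .
$$

The two normal velocities agree. Therefore

$$
\xi\cdot\nu=(1-\kappa)\tilde u\cdot\nu,\qquad u-\tilde u=w-(1-\kappa)P\tilde u .
$$

In particular $u-w$ and $\nabla_\Gamma(u-w)$ are bounded along $X$. So are $\nabla_\Gamma q$ and $\nabla^2_\Gamma q$, by the jump condition and (B1).

On the interface $D_t=\tilde D_t+(u-\tilde u)\cdot\nabla_\Gamma$. The two momentum equations, and (4) for $\tilde u$, give

$$
\begin{aligned}
PD_t\xi&=-\nabla_\Gamma q-\kappa P\big((u-\tilde u)\cdot\nabla_\Gamma\big)\tilde u,\\
D_t\nu&=-\nu_j\nabla_\Gamma\tilde u_j+\big((u-\tilde u)\cdot\nabla_\Gamma\big)\nu .
\end{aligned}
$$

Both right sides are affine in $w$. Also

$$
D_tw=F:=PD_t\xi-(\xi\cdot\nu)D_t\nu-(w\cdot D_t\nu)\nu.\tag{8}
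$$

The last term is normal. Hence $w\cdot D_tw\le C(1+|w|^2)$, which proves (a).

For (b), note that $F$ is a quadratic polynomial in $w$. Its coefficients are polynomials in $\nu,\nabla_\Gamma\nu,\tilde u,\nabla_\Gamma\tilde u,\nabla_\Gamma q$. So for a unit tangent vector $e$ at $X(t)$,

$$
|\partial_eF|\le CU(U+|\partial_ew|).\tag{9}
$$

Let $\lambda(t)$ be the maximum of $e\cdot\partial_ew$ over such $e$. Then $|\lambda-\Lambda|\le C$. Both $\lambda$ and $b$ are Lipschitz in $t$ along $X$. Fix a time at which both are differentiable, and a maximizing vector $e$.

This vector is an eigenvector of the symmetric part of the tangential form $(e,f)\mapsto f\cdot\partial_ew$. So for unit tangent $f$,

$$
f\cdot\partial_ew=\lambda\,e\cdot f+\tfrac12\omega(e,f)+O(1).
$$

Also $\nu\cdot\partial_ew=-w\cdot\partial_e\nu=O(U)$. It follows that both $\partial_ew$ and $\partial_eu$ have the form

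$$
\lambda e+a+O(U),\qquad a\perp e,\quad|a|\le b,
$$

with the same vector $a$.

Transport $e$ by the flow. Then $D_te=\partial_eu$ and $D_t(\partial_ew)=\partial_eF$. The quotient $e\cdot\partial_ew/|e|^2$ touches $\lambda$ from below at the chosen time, so their derivatives agree there. By (9),

$$
\dot\lambda=\partial_eu\cdot\partial_ew+e\cdot\partial_eF-2\lambda\,e\cdot\partial_eu\le-\lambda^2+b^2+CU(|\lambda|+b+U).\tag{10}
$$

By Helmholtz's theorem, $\omega(e,f)$ is constant for transported vectors $e,f$. The same touching argument, applied to $|\omega(e,f)|/(|e||f|)$, gives

$$
\dot b\ge-2\Lambda b\ge-2(\lambda+C)b.\tag{11}
$$

Let $\mu=\lambda-\theta b$, where $0\le\theta(t)\le1$. We have $-\lambda^2+2\theta\lambda b=-\mu^2+\theta^2b^2$. So (10) and (11) give

$$
\dot\mu\le-\mu^2+2b^2+C_1U(|\mu|+b+U)-\dot\theta b,
$$

with $C_1$ independent of $\theta$. If $b\equiv0$, take $\theta=0$. Otherwise take $\theta=\int_{t_1}^t(2b+C_1U)$, which is at most $1$ when $c_0$ is small. In both cases

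$$
\dot\mu\le-\mu^2+C_1U(|\mu|+U).
$$

Hence $\mu\le\max(\lambda(t_1),(C_1+1)U)$. Since $\Lambda\le\mu+b+C$, this proves (b). ∎

## 5. Proof of Theorem B

By (B1) and (B2), $V$ and $\nabla_\Gamma V$ are bounded.

Fix either fluid, times $t_0\le t<T$, and a trajectory of that fluid on the interface. Let $t_1$ be the last time in $[t_0,t]$ at which $N\le M$ on the trajectory. If there is no such time, put $t_1=t_0$.

At time $t_1$, either $|u|$ and $\Lambda$ are at most $M$, or $t_1=t_0$. If $t_1<t$, then $\tilde N\le M$ on $[t_1,t]$, by (B2) and continuity. So Lemma 5 applies on that interval.

With $t_0=0$, Lemma 5(a) gives $|u^\pm|\le Ce^{Ct}$ on $\Gamma_t$. Here $C$ also depends on the initial data. Put $U=Ce^{CT}$. By (B3), we can choose $t_0<T$ with

$$
\int_{t_0}^T\big(\|b^\pm\|_\infty+U\big)\,dt\le c_0 .
$$

Lemma 5(b) then gives, on all of $\Gamma_t$ for $t\ge t_0$,

$$
\Lambda\le\bar\Lambda(t):=\|\Lambda(t_0)\|_\infty+\|b(t)\|_\infty+CU .
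$$

This function is integrable. Apply Proposition 4 to every trajectory on the interface, for each fluid, with $\ell_*=\min(\ell_0,d(t_0))$. It bounds $d$ from below on $[t_0,T)$. On $[0,t_0]$ the bound follows from compactness.

For the last assertion no smallness is needed in Lemma 5(b). So we may take $t_0=0$ and $U=Ce^{Ct}$ on $[0,t]$. Proposition 4 gives $d(t)\ge\exp(-Ce^{Ct})$. ∎

## 6. Proof of Theorem A

In this section constants may depend on the solution, but not on $t$. The energy

$$
\tfrac12\int\rho|u|^2+\sigma|\Gamma_t|+g\int\rho x_n
$$

is conserved, so $\|u^\pm\|_{L^2}$ is bounded. Since $z\in C^4$, (B1) holds and $V$ is bounded in $C^3$.

We now write $u,p,\rho$ for the functions defined piecewise on both fluids, and take their derivatives piecewise. Normalize $\int_{\mathcal D}p=0$ and put

$$
U(t)=1+\sup_{s\le t}\|u(s)\|_{L^\infty(\mathcal D)},\qquad A(t)=\|\nabla p(t)\|_{L^\infty(\mathcal D)} .
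$$

The main task is to bound $U$. Add the wall to $\Sigma$, with a time-independent parametrization, so that $S_t=z(\Sigma,t)$ for $t\le T$.

### 6.1. Local structure and basic estimates

A point $x_0\in\overline{\mathcal D}$ has finitely many preimages under $z(\cdot,T)$, say $m\ge0$. The corresponding sheets have a common tangent plane at $x_0$, since a transversal intersection would persist for $t<T$.

Choose coordinates centred at $x_0$, and put $Z_r=B_r'\times(-r,r)$. For small $r$ and $t$ near $T$, the set $S_t\cap Z_{4r}$ consists of $m$ graphs. They are $C^4$ in $(x',t)$ up to time $T$ and satisfy

$$
\varphi_1<\dots<\varphi_m\ \ (t<T),\qquad|\varphi_j|\le r/2,\qquad\varphi_j(0,T)=0,\quad\nabla\varphi_j(0,T)=0 .
$$

If $x_0\in\partial\mathcal D$, we arrange that $\varphi_m$ is the wall and that $\mathcal D$ lies below it.

Put $\varphi_0=-4r$, $\varphi_{m+1}=4r$ and $h_j=\varphi_{j+1}-\varphi_j$. Let $E_j(t)$ be the layer between $\varphi_j$ and $\varphi_{j+1}$. We omit $E_m$ if it lies outside $\mathcal D$. The bottom layer $E_0$ always has thickness at least $3r$. Finitely many cylinders $Z_r$ cover $\overline{\mathcal D}$.

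Since $\nabla u$ is symmetric,

$$
\Delta p=-\rho|\nabla u|^2\quad\text{in each fluid}.\tag{12}
$$

Differentiate $x_n=\varphi_j(x',t)$ twice along a trajectory. On each side of the graph that is occupied by fluid, this gives

$$
-\rho^{-1}(-\nabla\varphi_j,1)\cdot\nabla p=\partial_t^2\varphi_j+2u'\cdot\nabla\partial_t\varphi_j+\nabla^2\varphi_j(u',u').\tag{13}
$$

So $|\partial_\nu p|\le CU^2$ on $S_t$. The jump $q_j(x')$ of $p$ across an interface graph $\varphi_j$ is bounded in $C^1$. Therefore

$$
|\nabla p^+-\nabla p^-|\le CU^2\quad\text{on }\Gamma_t.\tag{14}
$$

As in [12], remove the jumps by setting, in each cylinder,

$$
p^*=p-\sum_jq_j(x')\mathbf 1_{\{x_n>\varphi_j\}}.\tag{15}
$$

This function is Lipschitz, with $|\nabla p^*|\le A+C$, and $|p-p^*|\le C$. Since $\mathcal D$ is connected, $\|p\|_\infty\le C(1+A)$.

Integrating (12) gives $\int\rho|\nabla u|^2\le CU^2$. Multiplying (12) by $p$ and integrating then gives

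$$
\|\nabla p\|_{L^2}^2\le C(1+A)U^2.\tag{16}
$$

We use two standard local estimates for the Neumann problem [1]. They hold in a ball, or in a one-sided neighbourhood of a $C^4$ graph, with a smaller neighbourhood on the left:

$$
\begin{aligned}
\|\nabla f\|_{C^{2,1/2}}&\le C\big(\|\nabla f\|_{L^2}+\|\partial_\nu f\|_{C^3}\big)\qquad\text{if }\Delta f=0,\\
\|\nabla f\|_{C^{0,1/2}}&\le C\big(\|\nabla f\|_{L^2}+\|\Delta f\|_{L^\infty}+\|\partial_\nu f\|_{C^1}\big).
\end{aligned}\tag{17}
$$

Apply the first to a local potential of $u$. Then apply the second to $p$, using (12) and (13). At points of $\overline{E_j(t)}\cap Z_{3r}$ where $h_j\ge\varepsilon$, we obtain

$$
|u|+|\nabla u|+|\nabla^2u|\le C_\varepsilon,\qquad|\nabla p|\le C_\varepsilon\big(1+\|\nabla p\|_{L^2}\big).\tag{18}
$$

### 6.2. Two pressure estimates

**Lemma 6.** $A(t)\le CU(t)^2$.

*Proof.* Otherwise there are $t_k\to T$ with $A_k/U_k^2\to\infty$, where $A_k=A(t_k)$ and $U_k=U(t_k)$. Choose points at which $|\nabla p(t_k)|\ge A_k/2$. We may assume that they converge. Work in a cylinder centred at their limit, and let $x_k'\to0$ be their horizontal coordinates.

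By (16) and (18), $|\nabla p|=o(A_k)$ in the outer layers $E_0$ and $E_m$, within $Z_{3r}$. By (14), the jumps of $\nabla p$ are $o(A_k)$. So we reach a contradiction once we prove the following claim.

*Claim. For $1\le j<m$, the oscillation of $\nabla p(t_k)$ on the vertical segment of $E_j(t_k)$ over $x_k'$ is $o(A_k)$.*

Let $\delta_k\to0$ be the length of this segment and $x_k$ its lower end. In the layer define

$$
p_k(y)=\frac{p(x_k+\delta_ky)-p(x_k)}{A_k\delta_k},\qquad u_k(y)=\frac{u(x_k+\delta_ky)}{\sqrt{A_k\delta_k}} .
$$

The rescaled faces converge locally in $C^4$ to $\{y_n=0\}$ and $\{y_n=1\}$. We have $|\nabla p_k|\le1$ and $\Delta p_k=-\rho|\nabla u_k|^2$.

Call the part of the rescaled layer over a unit ball a *cell*. Testing the last equation with a horizontal cutoff bounds $\|\nabla u_k\|_{L^2}$ on any fixed cell, for large $k$. The bound does not depend on the cell.

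Let $a$ be any constant vector with $|a|\le U_k/\sqrt{A_k\delta_k}$. On the faces,

$$
(u_k-a)\cdot\nu=\frac V{\sqrt{A_k\delta_k}}-a\cdot\nu .
$$

The $y'$-derivatives of this function, of orders one to three, are

$$
O\big(\delta_kU_k/\sqrt{A_k\delta_k}\big)=o(1).\tag{19}
$$

Take $a$ to be the mean of $u_k$ on a cell. The Poincaré and trace inequalities bound $u_k-a$ in $L^2$ of the cell and of its faces. With (19), the Neumann data are bounded in $C^3$. By (17), $\nabla u_k$ is bounded in $C^{1,1/2}$ on a smaller cell, again independently of the cell.

Along a subsequence, $u_k-u_k(0)$ therefore converges to a field $\bar u$ on the slab $0\le y_n\le1$. This field is curl free and divergence free, with bounded gradient. By (19) with $a=u_k(0)$, the component $\bar u_n$ is constant on each face.

For $i<n$, the function $\partial_i\bar u_n$ is bounded, harmonic, and zero on both faces. Odd reflection and Liouville's theorem show that it vanishes. So $\bar u_n$ is an affine function of $y_n$, and $\partial_n\bar u'=0$. Then $\bar u'$ is harmonic on $\mathbb R^{n-1}$ with bounded gradient, hence affine. Thus $\nabla\bar u$ is constant.

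By (13) and the bound on $\nabla u_k$, the Neumann data of $p_k$ have local $C^1$ norm at most

$$
C\big(U_k^2+U_k\sqrt{A_k\delta_k}\big)/A_k\to0 .
$$

By (17), a subsequence of $p_k$ converges locally in $C^1$, up to the faces. The limit $\bar p$ has bounded gradient, constant Laplacian and zero Neumann data. Repeated even reflection extends it to $\mathbb R^n$ with the same Laplacian. Its gradient is bounded and harmonic, hence constant.

This argument applies to every subsequence, so the claim follows. ∎

**Lemma 7.** *If $U(t)\to\infty$ as $t\to T$, then $\|p(t)\|_\infty=o(U(t)^2)$.*

*Proof.* Let $t_k\to T$. By Lemma 6 and (15), a subsequence of $p(t_k)/U_k^2$ converges uniformly to a Lipschitz function $\bar p$ of mean zero. The piecewise gradients converge weak-$*$ to $\nabla\bar p$. We show that $\bar p=0$.

Fix a cylinder, a layer $E_j$, and $\eta\in C_c^\infty(Z_{3r})$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Put

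$$
\chi_\varepsilon(x')=\chi\big(h_j(x',T)/\varepsilon\big).
$$

For large $k$ we have $h_j(\cdot,t_k)\ge\varepsilon$ on the support of $\chi_\varepsilon$. By (12), (13) and (18),

$$
\Big|\int_{E_j(t_k)}\nabla p\cdot\nabla(\eta\chi_\varepsilon)\Big|\le C_{\varepsilon,\eta}.
$$

Divide by $U_k^2$ and let $k\to\infty$. This gives $\int_{E_j(T)}\nabla\bar p\cdot\nabla(\eta\chi_\varepsilon)=0$. The cutoff can be removed, because

$$
\int_{E_j(T)}|\nabla\chi_\varepsilon|\,dx\le C\,\big|\{x':0<h_j(x',T)\le3\varepsilon\}\big|\to0 .
$$

Sum over $j$ and use a partition of unity. We obtain $\int_{\mathcal D}\nabla\bar p\cdot\nabla\eta=0$ for all $\eta\in C^\infty(\overline{\mathcal D})$. By density we may take $\eta=\bar p$. So $\bar p$ is constant, hence zero. ∎

### 6.3. The velocity is bounded

**Lemma 8.** $\sup_{t<T}U(t)<\infty$.

*Proof.* Suppose not. Since $|u|^2$ is subharmonic in each fluid, there are times $t_k\to T$ and points of $S_{t_k}$ at which $|u|=U_k-1\to\infty$. We may assume that these points belong to the same component $\Sigma_0$ of $\Sigma$ and to the same fluid. All traces below are taken from that fluid.

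Consider the one-form $\alpha_t=u\cdot dz$ on $\Sigma_0$. Euler's equation and the symmetry of $\nabla u$ give

$$
\partial_t\alpha_t=d\big(u\cdot z_t-\tfrac12|u|^2-p/\rho\big).
$$

Thus $\alpha_t=\alpha_0+d\Phi$, where

$$
\Phi(\cdot,t)=\int_0^t\big(u\cdot z_t-\tfrac12|u|^2-p/\rho\big)\,ds .
$$

For $\tau\le0$ put

$$
\Phi_k(\cdot,\tau)=U_k^{-1}\Big(\Phi(\cdot,t_k+\tau/U_k)-\min_{\Sigma_0}\Phi(\cdot,t_k)\Big).
$$

In the metric induced at time $t$ we have $|u|^2=|\alpha_t|^2+V^2$. These metrics converge to the one induced by $z(\cdot,T)$, which we use from now on. Lemma 7 gives

$$
\partial_\tau\Phi_k+\tfrac12|d\Phi_k|^2=o(1),\tag{20}
$$

uniformly on bounded $\tau$-intervals.

We show that $\Phi_k\to0$, by the usual Hopf–Lax comparison. At a spatial minimum $d\Phi_k=0$. So (20) gives $\min\Phi_k(\cdot,\tau)=o(1)$ on bounded intervals. Along any path $\gamma$ in $\Sigma_0$, (20) also gives

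$$
\frac d{d\tau}\Phi_k(\gamma(\tau),\tau)\le\tfrac12|\dot\gamma|^2+o(1).
$$

Fix $L>0$. Join a minimum point at time $\tau-L$ to an arbitrary point at time $\tau$ by a minimizing geodesic of constant speed. This yields

$$
\Phi_k(\cdot,\tau)\le\frac{(\operatorname{diam}\Sigma_0)^2}{2L}+o(1).
$$

Since $L$ is arbitrary, $\Phi_k\to0$ uniformly on $\Sigma_0\times[-1,0]$.

Now follow the particle $z(a(t),t)$ whose speed at time $t_k$ is $U_k-1$. By Lemma 6, its acceleration before $t_k$ is at most $CU_k^2$. So its speed is at least $U_k/2$ for $-c\le\tau\le0$, with a fixed $c\in(0,1]$. Since $dz(\dot a)=u-z_t$, on that interval

$$
\frac d{dt}\Phi(a(t),t)=\tfrac12|u|^2-p/\rho-\alpha_0(\dot a)\ge\big(\tfrac18-o(1)\big)U_k^2 .
$$

Hence $\Phi_k$ increases along this path by at least $c/8-o(1)$. This contradicts $\Phi_k\to0$. ∎

### 6.4. Conclusion

Suppose some point has $m\ge2$ preimages at time $T$, counting the wall. Work in its cylinder. The lowest graph $\varphi_1$ belongs to the interface. Let $\tilde u$ be the velocity below it and $u$ the velocity above it.

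By (18) in $E_0$, the quantity $\tilde N$ is bounded on this graph over $B'_{3r}$. By Lemma 8, all speeds are bounded by a constant $U$. Choose $t_0$ close to $T$, with $U(T-t_0)<r$.

A particle on this graph that is over $B'_{2r}$ at a time $t\ge t_0$ stayed on it, over $B'_{3r}$, throughout $[t_0,t]$. Lemma 5(b), with $b=0$, therefore gives $\Lambda\le C$ on the graph over $B'_{2r}$ for $t_0\le t<T$.

Apply Proposition 4 to the trajectory that ends at $(0,\varphi_1(0,t))$ at time $t$. This trajectory stays over $B_r'$, so we may take $\ell_*=\min(\ell_0,r^2,d(t_0))$. It follows that the thickness $\ell$ at its endpoint is bounded below, uniformly as $t\to T$.

But $\varphi_2(0,t)-\varphi_1(0,t)\to0$, and the slopes of both graphs at $0$ tend to zero. So that thickness tends to zero, a contradiction.

Hence $z(\cdot,T)$ is an injective immersion of a compact manifold, with the wall included. This proves Theorem A. ∎
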